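\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\varepsilon}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{ede}{Definition}[section]
\newtheorem{epr}[ede]{Proposition}
\newtheorem{ath}[ede]{Theorem}
\newtheorem{elem}[ede]{Lemma}

\begin{document}

\title{Conformal vector fields are locally M\"obius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A zero of a conformal vector field $\xi$ determines a conformal vector field of the flat model, called its holonomy field. We show that in dimension at least $3$, and in any signature, $\xi$ is smoothly conjugate to its holonomy field around the zero. This answers a question of Frances and Melnick. We also show that the conformal curvature vanishes to infinite order at every non-linearizable zero, so that a connected analytic manifold with such a zero is conformally flat. As an application, we describe the essential points of $\xi$.
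\end{abstract}

\maketitle

\section{Introduction}

The local behavior of a Riemannian conformal vector field is known from the work of D. Alekseevskii \cite{a} and Ch. Frances \cite{fr}: in dimension $n\ge3$, around a zero, either the field is linearizable or the metric is conformally flat. F. Belgun, A. Moroianu and L. Ornea \cite{bmo} proved that its {\em essential} points, those around which it is not Killing for any metric of the conformal class, are isolated zeros.

In indefinite signature the zero set and the essential set were determined by A. Derdzinski \cite{d1,d2}. Much less is known about the field itself near these sets. The candidates for its normal form are the following.

\begin{ede}
A {\em M\"obius field} is a conformal vector field of the flat space $\R^{p,q}$, $p+q\ge3$. The {\em holonomy field} of a conformal vector field $\xi$ at a zero $x_0$ is the M\"obius field obtained by evaluating the normal Cartan connection on the lift of $\xi$ at a point above $x_0$ (see Section \ref{s2}).
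\end{ede}

The holonomy field vanishes at $0$ and depends only on the $2$-jet of $\xi$. Ch. Frances and K. Melnick asked whether $\xi$ is always locally conjugate to it \cite[Question 1.1]{fm}. They proved this for analytic Lorentzian metrics, and for analytic metrics of any signature when the linear part of $\xi$ is semisimple. In both cases they showed that $\xi$ is linearizable or the metric is conformally flat. For smooth metrics whose linearized flow at $x_0$ is relatively compact, they showed that $\xi$ is linearizable or $x_0$ lies in the closure of a conformally flat open set. The recent paper \cite[Section 2.2]{dfmpz}, on the Lorentzian case, notes that there is no classification of the smooth normal forms.

We answer the question without any restriction.

\begin{ath}\label{main}
Let $\xi$ be a conformal vector field on a smooth conformal manifold $(M,c)$ of signature $(p,q)$ and dimension $n\ge3$. Around each of its zeros, $\xi$ is $C^\infty$-conjugate to its holonomy field. If $(M,c)$ is analytic, the conjugacy can be chosen analytic.
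\end{ath}

The first step extends the dichotomy of \cite{fm} to all signatures and all linear parts.

\begin{ath}\label{flat}
Let $x_0$ be a zero of $\xi$ as above. Then $\xi$ is linearizable at $x_0$, or the Weyl and Cotton tensors vanish to infinite order at $x_0$. If $(M,c)$ is connected and analytic, then $\xi$ is analytically linearizable at $x_0$, or $(M,c)$ is conformally flat.
\end{ath}

This is sharp: a smooth metric with a non-linearizable zero may have no conformally flat open subset (see the end of Section \ref{s2}). In particular the conjugacy in Theorem \ref{main} cannot in general be conformal.

To prove Theorem \ref{flat}, we study the Taylor series of the curvature along a circle or a null geodesic on which the nilpotent part of the holonomy acts parabolically. The use of $\mathfrak{sl}_2$-triples along such curves comes from \cite{fm,cm,mn}. The argument can be seen as a formal analogue of the theorem of Y.-G. Ye \cite{ye} and F. Belgun \cite{b} that a complex conformal manifold with a rational null geodesic is flat. For Theorem \ref{main}, we make $\xi$ agree with its holonomy field to infinite order along larger and larger sets: the zero, the orbits trapped in a center manifold, and the whole center manifold. A classical argument of Sternberg type then concludes.

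As an application, we recover in Theorem \ref{ess} the local structure of the essential set found in \cite{bmo,d2}, and show that on a connected analytic manifold which is not conformally flat, a zero is essential exactly when the divergence does not vanish there.

\section{The curvature at a non-linearizable zero}\label{s2}

A smooth object is called {\em flat along} a set if it vanishes to infinite order at each point of that set. We write $O(\delta^\infty)$ for a quantity which is $O(\delta^m)$ for every $m$, and similarly $O(t^{-\infty})$.

Let $V=\R e\oplus\R^n\oplus\R f$, where $\R^n=\R^{p,q}$ is orthogonal to the null vectors $e,f$, and $\la e,f\ra=1$. Let $G=\mathrm O(V)$ and let $P$ be the stabilizer of the ray $\R_+e$. With $(x\wedge y)v=\la y,v\ra x-\la x,v\ra y$, we have
$$\g=\g_{-1}\oplus\g_0\oplus\g_1,\quad \g_{-1}=\R^n\wedge f,\quad \g_1=e\wedge\R^n,\quad\p=\g_0\oplus\g_1,$$
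where $\g_0$ preserves $\R e$ and $\R f$. We identify $x\in\R^n$ with $x\wedge f$. The map
$$\ell(x)=\exp(x)e=e+x-\tfrac12\la x,x\ra f$$
is a chart of the space $G/P$ of null rays. We write $ax$ for the action of $a\in G$ in this chart, and define $j(a,x)\in P$ by $a\exp(x)=\exp(ax)j(a,x)$. The M\"obius field $\xi_A$ of $A\in\g$ is the generator of $x\mapsto\exp(tA)x$.

Let $\pi:B\to M$ be the Cartan bundle of $c$ and $\omega$ its normal Cartan connection \cite[Section 1.6]{cs}. Its curvature, which consists of the Weyl and Cotton tensors, is a $P$-equivariant map
$$\kappa:B\to\E_0:=\Lambda^2(\g/\p)^*\otimes\p.$$
Put $\hat A=\omega^{-1}(A)$ for $A\in\g$, and define $\kappa_0=\kappa$, $\kappa_{k+1}=(\kappa_k,A\mapsto\hat A\kappa_k)$. Then $\kappa_{k+1}$ is equivariant with values in the $P$-module
$$\E_{k+1}=\{(v,\phi)\in\E_k\oplus\mathrm{Hom}(\g,\E_k):\ \phi(A)=-Av\ \ \forall A\in\p\}.$$
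As $\g_0$-modules,
\begin{equation}\label{mod}
\E_0\simeq\Lambda^2\g_1\otimes\p,\qquad\E_{k+1}\simeq\E_k\oplus(\g_1\otimes\E_k).
\end{equation}
We call $b\in B$ a {\em flat point} if $\kappa_k(b)=0$ for all $k$.

A {\em path} will be an absolutely continuous map $\gamma:[0,1]\to\R^n$ with $\gamma(0)=0$. Its {\em development} from $b$ is the curve $\beta$ in $B$ with $\beta(0)=b$ and $\omega(\dot\beta)=\dot\gamma$. We write $b\star\gamma=\beta(1)$, and $b\star x$ when $\gamma$ is the segment from $0$ to $x$. For $a\in P$ such that $a\gamma$ stays in the chart,
\begin{equation}\label{equi}
(ba)\star\gamma=(b\star a\gamma)\,j(a,\gamma(1)).
\end{equation}
Indeed, multiplying the development of $a\gamma$ by $j(a,\gamma(s))$ gives a curve issued from $ba$ whose $\omega$-velocity is the Maurer--Cartan velocity $\dot\gamma$ of $a\exp\gamma$.

At a flat point $b$, the brackets of the fields $\hat x$, $x\in\R^n$, are flat. Hence for $\sigma(x)=b\star x$ the form $\sigma^*\omega-dx$ is flat at $0$, and $(b\star x)\star x'$ agrees with $b\star(x+x')$ to infinite order at $x=x'=0$.

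A conformal field $Y$ has a $P$-invariant lift $\hat Y$ preserving $\omega$. We set $c_Y=\omega(\hat Y)$. If $b$ lies above a zero $x_0$ of $\xi$, then $C:=c_\xi(b)\in\p$ is the {\em holonomy}, and $\xi_C$ is the holonomy field. The flow of $\hat\xi$ sends $b$ to $b\exp(tC)$, so
\begin{equation}\label{ann}
C\kappa_k(b)=0\qquad\forall k.
\end{equation}
Changing $b$ in its fiber conjugates $C$ by an element of $P$.

Theorem \ref{flat} will follow from a pointwise statement, in which no vector field appears.

\begin{epr}\label{key}
Let $b\in B$, and let $N\in\p$ be nilpotent on $V$ with $e\in\im N$. If $N\kappa_k(b)=0$ for all $k$, then $b$ is a flat point.
\end{epr}

\begin{proof}
We have $Ne=0$. Choose $v$ with $Nv=e$; then $v\perp e$. There are two cases.

(i) {\em The vector $v$ can be chosen null.} Subtracting a multiple of $e$, we assume $v\in\R^n$. Take any null $v'\in\R^n$ with $\la v,v'\ra=1$, and put $\Pi=\mathrm{span}(e,v)$ and $u=v\in\g_{-1}$.

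(ii) {\em No vector of $v+\ker N$ is null.} Then $v$ is orthogonal to the totally null space $\ker N\cap\im N$, so $v\in\im N+\ker N$ and we may assume $v=Nv_1$. Since $\la e,v_1\ra=-\la v,v\ra\ne0$, we can make $v_1$ null by adding a multiple of $e$. After moving $b$ by an element of $\exp\g_1$, we have $v_1\in\R f$. Then $v\in\R^n$ and $Nf=-v'$, where $v'=v/\la v,v\ra$. Put $\Pi=\mathrm{span}(e,v,f)$ and $u=2v\in\g_{-1}$.

In both cases let $\eta=e\wedge v'$ and $h=[\eta,u]$. Then $(\eta,h,u)$ is an $\mathfrak{sl}_2$-triple preserving $\Pi$, and $N=\eta$ on $\Pi$. In case (i), $h$ is $1$ on $e,v'$, is $-1$ on $f,v$, and vanishes on their orthogonal complement. Its eigenvalues on $\g_1$ are $2,1,\ldots,1,0$, so they are at least $1$ on $\Lambda^2\g_1$. They are at least $-1$ on $\p$. By \eqref{mod}, the eigenvalues of $h$ on every $\E_k$ are non-negative integers. In case (ii), $h=2e\wedge f$ acts by $2i$ on $\g_i$, and its eigenvalues on $\E_k$ are positive. We claim that in both cases
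\begin{equation}\label{claim}
h\kappa_k(b)=\eta\kappa_k(b)=0\qquad\forall k.
\end{equation}

Let $F(s)\in\E_k[[s]]$ be the Taylor series of $\kappa_k(b\star su)$. It is determined by the vectors $\kappa_l(b)$, so it does not change when $b$ is replaced by $b\exp(tN)$. The map $\exp(tN)$ sends $su$ to $s'u$, with $s'=s/(1+ts)$. Thus \eqref{equi} gives
\begin{equation}\label{F}
F(s')=j(\exp(tN),su)F(s).
\end{equation}
Consider the homomorphism $\mathrm{SL}_2(\R)\to G$ defined by the triple, with $\eta$ upper triangular, and let $J$ be the image of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. The element $r(t)=J^{-1}\exp(-t\eta)\exp(tN)J$ fixes $\Pi$ pointwise, so it lies in $P$. Both $r(t)$ and its inverse are polynomial in $t$, and $r(0)=1$. A multiplication of $2\times2$ matrices shows that for $s>0$
$$Q(s):=\exp(-su)\exp(N/s)J=s^{-h}\exp(-s\eta)\,r(1/s)\in P.$$
Hence $Q(s)^{\pm1}$ act on $\E_k$ by Laurent polynomials. As $1/s'=1/s+t$, the first expression shows that $Q(s')=j(\exp(tN),su)Q(s)$. By \eqref{F}, the Laurent series $Q(s)^{-1}F(s)$ is invariant under $s\mapsto s'$. Differentiating at $t=0$, we see that it is a constant $F_0$. Therefore
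$$\exp(s\eta)\,s^hF(s)=r(1/s)F_0.$$
The left side has no negative powers of $s$, and the right side has no positive ones. Both are thus equal to $F_0$, and $s^hF(s)=\exp(-s\eta)F_0$. Setting $s=0$ gives $hF_0=0$. The component of this identity in the $2$-eigenspace of $h$ says that $s\eta F_0$ is divisible by $s^2$, so $\eta F_0=0$. It follows that $F(s)=F_0$, which proves \eqref{claim}.

In case (ii), $h$ is invertible on $\E_k$ and we are done. In case (i), the possible vectors $v'$ span $\R^n$ because $n\ge3$. By \eqref{claim}, all of $\g_1$ annihilates the vectors $\kappa_k(b)$. We conclude by applying the argument of case (ii) to $e\wedge x$ in place of $N$, with $x\in\R^n$ non-null and $v=x/\la x,x\ra$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
Let $C=H+E+N$ be the real Jordan decomposition of the holonomy into commuting hyperbolic, elliptic and nilpotent parts. All three lie in $\p$, and $He=\lambda e$, $Ee=Ne=0$. Since $H+E$ is semisimple and preserves $e^\perp$, it has an eigenvector $f'$ with $\la e,f'\ra=1$, whose eigenvalue is $-\lambda$. This vector is null if $\lambda\neq0$, and can be made null by adding a multiple of $e$ if $\lambda=0$. After changing $b$ we have $f'=f$, that is, $H,E\in\g_0$.

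If $e\notin\im N$, the invariant subspace $\ker N$ is not contained in $e^\perp$, so we can take $f'\in\ker N$. Then $C\in\g_0$. As in \cite{fm}, \eqref{equi} shows that $\xi$ is the linear field $\xi_C$ in the chart $x\mapsto\pi(b\star x)$, which is analytic if $c$ is.

If $e\in\im N$, we use that the modules $\E_k$ are algebraic, so that they preserve Jordan decompositions. Then \eqref{ann} implies $N\kappa_k(b)=0$ for all $k$, and $b$ is a flat point by Proposition \ref{key}. In the connected analytic case this gives $\kappa=0$.
\end{proof}

When $\kappa=0$, the same chart identifies $c$ with the flat structure and $\xi$ with $\xi_C$. The analytic part of Theorem \ref{main} is thus also proved.

\medskip
\noindent{\bf Remark.} On $\R^4$, consider the metric $g=2\,du\,dv+2\,dx\,dy+F\,du^2$, where the smooth function $F$ equals $u^{-4}e^{2/u}x^2$ for $u<0$ and $u^{-4}e^{-2/u}y^2$ for $u>0$. The field
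$$\xi=u^2\partial_u-xy\,\partial_v+(u+1)x\,\partial_x+(u-1)y\,\partial_y$$
satisfies $\xi F=-2uF$, whence $\Lie_\xi g=2ug$. It is not linearizable at $0$, since its zero set is a line while its linear part has a two-dimensional kernel. The Weyl tensor of this plane wave is given by the trace-free Hessian of $F$ in $(x,y)$, which is non-zero wherever $u\ne0$. So no open set is conformally flat.

\section{Proof of the main result}

We keep the notation of the last proof. It remains to treat the case where $H,E\in\g_0$, $e\in\im N$ and $b$ is a flat point. Replacing $\xi$ by $-\xi$, we assume $\lambda\ge0$. Neighborhoods of $0$ will be shrunk without mention.

Let $V_\mu$ be the eigenspaces of $H$, so $e\in V_\lambda$ and $f\in V_{-\lambda}$. In suitable linear coordinates, $\xi_H(x)=(H-\lambda)x=\sum\alpha_ix_i\partial_i$. We write $x=(z,w)=(z,w^-,w^+)$ according as $\alpha_i$ is zero, negative or positive, and put
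$$Z=\{w=0\}=\{\ell(x)\in V_\lambda\},\qquad\Sigma=\{w^+=0\}=\{\ell(x)\in V_{\le\lambda}\}.$$
The field $\xi_C$ is tangent to $Z$, to $\Sigma$, and to $\{w^-=0\}=\{\ell(x)\in V_{\ge\lambda}\}$.

Let $\A=C^\infty(Z)[[w]]$ be the algebra of Taylor series along a neighborhood of $0$ in $Z$, and $I$ the ideal generated by $w$. By Borel's lemma, every element of $\A$ comes from a smooth function. A tensor field $S$ has {\em weight} $\alpha$ if $\Lie_{\xi_H}S-\alpha S$ is flat along $Z$. Every Taylor series along $Z$ splits, monomial by monomial, into parts of pure weight. We call a chart centered at $x_0$ {\em adapted} if in this chart $\xi$ has weight $0$ and is tangent to $\Sigma$. A vector field of weight $0$ is tangent to $Z$.

We will change adapted charts as follows. Let $\tilde x_i\in\A$ have weights $\alpha_i$, vanish at $0$, and have independent differentials there. Each monomial of $\tilde w^\pm$ contains a factor from $w^\pm$. So the $\tilde x_i$ can be realized by smooth coordinates defining the same $Z$ and $\Sigma$. They define the same field $\xi_H$ up to a term flat along $Z$, so the new chart is again adapted.

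\subsection*{Construction of an adapted chart}

The lift $Y\mapsto\hat Y$ is given by a linear differential operator which is defined on all vector fields, and $\Lie_{\hat Y}\omega$ is a linear differential expression in the trace-free part of $\Lie_Yg$, for $g\in c$. This is the linearization of the fact that $\omega$ is a differential expression in $g$; see \cite[Section 3]{cap}. Cartan's formula gives
\begin{equation}\label{kill}
\Lie_{\hat Y}\omega=dc_Y+[\omega,c_Y]+\kappa(c_Y,\omega).
\end{equation}

\begin{elem}\label{jet}
Let $S\subset\R^n$ be a set in which every point is the end of a path contained in $S$. Let $\sigma$ be a smooth map from a neighborhood of $S$ to $B$, with $\sigma^*\omega-dx$ flat along $S$. If $\Lie_{\hat Y}\omega$ is flat along $\sigma(S)$ and $A=c_Y(\sigma(0))$, then $\Ad(\exp x)c_Y(\sigma(x))-A$ and $(\pi\sigma)^*Y-\xi_A$ are flat along $S$.
\end{elem}

\begin{proof}
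By the structure equation, $\kappa\circ\sigma$ is flat along $S$. By \eqref{kill}, so is the differential of $\Ad(\exp x)c_Y(\sigma(x))$, and integration along paths gives the first assertion. The second follows, because modulo $\p$ we have $\sigma^*\omega((\pi\sigma)^*Y)\equiv c_Y\circ\sigma$ and $\xi_A(x)\equiv\Ad(\exp(-x))A$.
\end{proof}

\begin{elem}\label{step1}
There is an adapted chart in which $c$ and $\xi$ agree to infinite order at $0$ with the flat structure and with $\xi_C$.
\end{elem}

\begin{proof}
The chart $\pi\sigma$, where $\sigma(x)=b\star x$, has the second property by Lemma \ref{jet} with $S=\{0\}$. All the changes below are infinitely tangent to the identity at $0$.

The flow of $\xi$ acts on the tractor bundle $B\times_PV$. It preserves the metric, the connection $\nabla$ induced by $\omega$, the null line subbundle $L$ defined by $e$, and the endomorphism $\mathcal C$ defined by $c_\xi$. In the frame $\sigma(x)\exp(-x)$ we have $L=\R\ell(x)$ and $\nabla=d+\Gamma$, where $\Gamma$ and $\mathcal C-C$ are flat at $0$.

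Let $\theta$ be the locally constant function near the spectrum of $C$ which equals $\mathrm{Re}\,\mu$ near each eigenvalue $\mu$. By holomorphic functional calculus, $\mathcal H=\theta(\mathcal C)$ is a smooth, invariant, skew-symmetric endomorphism. It is semisimple with the same eigenvalues as $H$, and $\mathcal H-H$ is flat at $0$. If $P_\mu(x)$ are its eigenprojections and $a=\sum P_\mu(x)P_\mu(0)$, the isometry $a(a^*a)^{-1/2}$ conjugates $H$ to $\mathcal H$. We change the frame by this isometry, and then change the chart so that $L=\R\ell(x)$ again. Now $\mathcal H=H$. The constant subbundles $V_\mu$ are invariant under the flow, so $\xi$ is tangent to $Z$ and to $\Sigma$.

The block diagonal part $\nabla^0=d+\Gamma^0$ of $\nabla$ with respect to $\bigoplus V_\mu$ is an invariant metric connection. Near $0$, the map $X\mapsto\nabla^0_X\ell$ identifies $TM$ with $L^\perp/L$. So there are a unique vector field $\zeta$ and a unique function $\psi$ with $\nabla^0_\zeta\ell=(H+\psi)\ell$. By invariance, $[\xi,\zeta]=0$. Moreover $\zeta-\xi_H$ is flat at $0$, and on $Z$ we have $\zeta=0$ and $\psi=-\lambda$. The components of $\ell$ satisfy
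$$\zeta(\ell_\mu)=(\mu+\psi-\Gamma^0(\zeta))\ell_\mu.$$
Thus $\zeta$ preserves the ideal $(w^+)$, and $\zeta w_i\equiv\alpha_iw_i$ modulo $I^2$. It follows that $\zeta$ acts like $\xi_H$ on every $I^k/I^{k+1}$.

On $\A/I^k$, the derivation $\zeta$ is therefore annihilated by a polynomial with real roots. Its semisimple part $\zeta_s$ is a derivation and a polynomial in $\zeta$, so it commutes with $\xi$. These derivations are compatible as $k$ varies. Let $\tilde x_i\in\A$ be the component of $x_i$ in the $\alpha_i$-eigenspace of $\zeta_s$. Modulo $I^k$, it is obtained by applying to $x_i$ a polynomial in $\zeta$ with value $1$ at $\alpha_i$. Hence $\tilde x_i-x_i$ is flat at $0$, $\tilde w\in I$ and $\tilde w^+\in(w^+)$. We realize the $\tilde x_i$ by smooth coordinates defining the same $Z$ and $\Sigma$. In these coordinates $\zeta_s=\xi_H$, so $\xi$ has weight $0$.
\end{proof}

\subsection*{The trapped set}

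We work in the chart of Lemma \ref{step1}. Let $g\in c$ be the metric with the same determinant as the flat metric, so that $\Lie_\xi g=\frac2n(\dv\xi)g$. Let $g_0$ be a metric whose Taylor series along $Z$ is the part of weight $-2\lambda$ of that of $g$. It agrees to infinite order at $0$ with the flat metric, which has this weight. Since $\xi$ and $\dv\xi$ have weight $0$, the tensors
$$\Lie_\xi g_0-\tfrac2n(\dv\xi)g_0\qquad\mbox{and}\qquad\Lie_{\xi_H}g_0+2\lambda g_0$$
are flat along $Z$.

{\em In this subsection, $B$, $\omega$ and $\kappa$ refer to $g_0$.} For $Y=\xi$ and $Y=\xi_H$, the form $\Lie_{\hat Y}\omega$ is flat along $\pi^{-1}(Z)$. At a suitable point $b$ above $0$, the values $c_Y(b)$ are $C$ and $H$ respectively. Fix $r>0$ such that the paths of length at most $4r$ develop from $b$ inside a compact ball of a chart of $B$. Differences of points of $B$ are taken in this chart.

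\begin{elem}\label{dev}
Let $\gamma,\tilde\gamma$ be paths of length at most $r$, and $\delta=\sup|\tilde\gamma-\gamma|$.
\begin{enumerate}
\item We have $b\star\tilde\gamma=b\star\gamma+O(\delta)$.
\item If the development of $\gamma$ consists of flat points, then
$$b\star\tilde\gamma=(b\star\gamma)\star(\tilde\gamma(1)-\gamma(1))+O(\delta^\infty).$$
\item If $\gamma$ lies in $Z$, its development lies above $Z$.
\end{enumerate}
The estimates are uniform in the paths.
\end{elem}

\begin{proof}
The differential of $(b',x)\mapsto b'\star x$ sends $(\hat y,y')$ to $\hat y+\hat y'$, up to an error which vanishes at $x=0$, and does so to infinite order when $b'$ is a flat point. Let $\beta$ be the development of $\gamma$. Then $\beta(s)\star(\tilde\gamma(s)-\gamma(s))$ solves the equation of the development of $\tilde\gamma$, up to an error whose integral is $O(\delta)$ in general and $O(\delta^\infty)$ in case (2). Gronwall's inequality gives (1) and (2).

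For (3), let $D(s)=c_{\xi_H}(\beta(s))-H$. Since $H\in\p$, the size of $\xi_H$ at $\pi\beta(s)$ is $O(|D|)$, and hence so is the distance from this point to $Z$. As $[\dot\gamma,H]=0$ and $\kappa(H,\cdot)=0$, \eqref{kill} gives $\dot D=O(|\dot\gamma||D|)$. Since $D(0)=0$, we get $D=0$.
\end{proof}

Put $a^t=\exp t(E+N)$ and $\nu^t=\exp(tN)$. The closure $\T$ of $\exp(\R E)$ is a torus which acts linearly on $\R^n$ and commutes with $H$ and $N$. We take the Euclidean norm on $\R^n$ to be $\T$-invariant.

Suppose that $\gamma$ is a path in $Z$ and that all $a^t\gamma$, $t\ge0$, are defined and have length at most $r$. By \eqref{equi} and Lemma \ref{dev}, the development $\beta(t,s)$ of $\gamma$ from $ba^t$ exists and lies above $Z$. There the lift of $Y=\xi-\xi_H$ commutes with the fields $\hat A$ and annihilates the $\kappa_k$. So $\partial_t\beta$ and $\hat Y(\beta)$ solve the same linear equation in $s$, and they agree at $s=0$. Hence $\kappa_k(\beta(t,1))$ is constant, and \eqref{equi} gives
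\begin{equation}\label{transp}
\kappa_k(b\star a^t\gamma)=j(a^t,\gamma(1))\,\kappa_k(b\star\gamma),\qquad t\ge0.
\end{equation}
The same holds with $t\le0$ throughout.

For $\e>0$ define the compact semialgebraic sets
$$K^\pm=\{z\in Z:\ \nu^{\pm t}z\mbox{ is defined and }|\nu^{\pm t}z|\le\e\ \ \forall t\ge0\},\qquad K=K^+\cup K^-.$$
They do not change if $\nu^t$ is replaced by $a^t$. We use the following facts from \cite[Chapters 2 and 9]{bcr}.
\begin{itemize}
\item A semialgebraic function of $t$ grows at most polynomially as $t\to\infty$. If it is bounded it converges, with rate $O(t^{-\rho})$ for some $\rho>0$. A continuous semialgebraic map on a compact set is H\"older.
\item In a semialgebraic family of continuous paths, the number of intervals of monotonicity of the coordinates is bounded. So the lengths are bounded by a constant times the diameters, and the $\ell^1$-arclength is a semialgebraic function.
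\item A compact semialgebraic set can be triangulated, and a semialgebraic family indexed by $\e$ is semialgebraically trivial over some interval $(0,\e_0)$. Both hold compatibly with finitely many given semialgebraic subsets.
\end{itemize}

We trivialize the family $K$ and triangulate its fiber, compatibly with $K^\pm$ and $\{0\}$. Let $K^*$ be the closed star of $0$, and for $y\in K^*$ let $\gamma_y$ be the path which is the segment from $0$ to $y$ in the triangulation. It lies in $K^+$ or in $K^-$. With the corresponding sign, the paths $\nu^{\pm t}\gamma_y$, $t\ge0$, lie in the ball of radius $\e$ and depend semialgebraically on $(\e,y,t)$. Their lengths are thus $O(\e)$. We fix $\e$ so that these lengths are at most $r$, and set
$$\beta(y)=b\star\gamma_y,\qquad y\in K^*.$$
By Lemma \ref{dev}, $\beta$ is continuous and takes values above $Z$. Let $K'$ be a smaller copy of $K^*$, homothetic in the triangulation and contained in $\{|y|<\e\}$. It is a compact neighborhood of $0$ in $K$.

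\begin{elem}\label{trap}
For every $y\in K'$, the point $\beta(y)$ is flat.
\end{elem}

\begin{proof}
We first treat any $y\in K^*$ such that $N\ell(y)\ne0$ or $\ell(y)\in\im N$. We assume that $\gamma_y$ lies in $K^+$, the other case being symmetric. Parametrize $\gamma^t=\nu^t\gamma_y$ proportionally to $\ell^1$-arclength. This family is semialgebraic and uniformly Lipschitz, so it converges uniformly to a path $\gamma^\infty$, with rate $O(t^{-\rho})$. Let $y_\infty=\gamma^\infty(1)$. The vector $\ell(y_\infty)$ is proportional to the last non-zero vector $N^i\ell(y)$, so it lies in $\ker N\cap\im N$.

For $k\in\T$ put $b_k=b\star k\gamma^\infty$ and $N_k=\Ad(\exp(-ky_\infty))N$. Then $N_k\in\p$ is nilpotent, $e\in\im N_k$, and $j(a^s,ky_\infty)=\exp(sE)\exp(sN_k)$. Apply \eqref{transp} at time $s\ge0$ to the path $k\gamma^t$, and let $t\to\infty$:
$$\kappa_l(b_{\exp(sE)k})=\exp(sE)\exp(sN_k)\,\kappa_l(b_k)\qquad\forall l.$$
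The left side is bounded in $s$, so the polynomial $\exp(sN_k)\kappa_l(b_k)$ is constant. By Proposition \ref{key}, every $b_k$ is a flat point.

Now $b\star a^t\gamma_y$ is at distance $O(t^{-\rho})$ from $b_{\exp(tE)}$, so $\kappa_l(b\star a^t\gamma_y)=O(t^{-\infty})$ by Taylor's formula. On the other hand $j(a^t,y)^{-1}=\exp(-y)a^{-t}\exp(a^ty)$ grows polynomially. By \eqref{transp}, $\kappa_l(\beta(y))=0$ for all $l$.

Suppose finally that $y\in K'$ and $\ell(y)\in\ker N\setminus\im N$. Take $v\in V_\lambda$ with $Nv=e$, and let $s>0$ be small. If $\lambda\ne0$, the vector $\ell(y)+sv$ is null, like all of $V_\lambda$. If $\lambda=0$, there is $v_0\in V_0\cap\ker N$ with $\la v_0,\ell(y)\ra\ne0$, and $\ell(y)+sv+s'v_0$ is null for some $s'=O(s)$. In both cases we obtain points $y'\in Z$ arbitrarily close to $y$ with $N\ell(y')=\delta e$, $\delta>0$. Since $\nu^ty'=y'/(1+t\delta)$, they belong to $K^+$, and hence to $K^*$. By the first part $\beta(y')$ is flat, and so is $\beta(y)$ by continuity.
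\end{proof}

\begin{elem}\label{step2}
There is an adapted chart in which $\xi-\xi_C$ is flat along $K$ near $0$.
\end{elem}

\begin{proof}
For $y\in K'$ put $\sigma_y(x)=\beta(y)\star(x-y)$. The development of $\gamma_y$ lies in $\beta(K')$, so it consists of flat points. The map $y\mapsto\gamma_y$ is H\"older for the uniform distance. Lemma \ref{dev}(2) therefore gives
$$\beta(y')=\sigma_y(y')+O(|y-y'|^\infty),\qquad y,y'\in K'.$$
Since $\beta(y)$ is flat, the derivatives at $x=y'$ of $\sigma_y(y')\star(x-y')$ and of $\sigma_y(x)$ differ by $O(|y-y'|^\infty)$. Hence so do those of $\sigma_{y'}$ and $\sigma_y$. Thus the Taylor series of the maps $\sigma_y$ at $y$ satisfy the compatibility conditions of Whitney's extension theorem \cite{w}. We obtain a smooth map $\sigma$ to $B$ which has the same Taylor series as $\sigma_y$ at every $y\in K'$.

The form $\sigma^*\omega-dx$ is flat along $K'$. By Lemma \ref{jet}, the local diffeomorphism $\Phi=\pi\sigma$ pulls back $\xi$ and $\xi_H$ to $\xi_C$ and $\xi_H$, up to terms flat along $K'$. In particular, if $y_i=x_i\circ\Phi^{-1}$, then $\xi_Hy_i-\alpha_iy_i$ is flat along $\Phi(K')\subset Z$. So in the Taylor series of $y_i$ along $Z$, every monomial of weight other than $\alpha_i$ has a coefficient which is flat along $\Phi(K')$. Discarding these monomials gives an adapted chart which agrees with $\Phi^{-1}$ to infinite order along $\Phi(K')$.
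\end{proof}

\subsection*{From the trapped set to a neighborhood}

The conformal structure is no longer needed.

\begin{elem}\label{step3}
There is an adapted chart in which $\xi-\xi_C$ is flat along $Z$ near $0$.
\end{elem}

\begin{proof}
In the chart of Lemma \ref{step2}, let $R$ be the product of $\xi-\xi_C$ with a cutoff function of $z$ which equals $1$ near $0$ and has small support. Then $R$ is defined near all of $Z$, has weight $0$, and is flat along $K$. The flow of $Y_0=\xi_{E+N}$ is $a^t$. Let $\phi^t$ be the flow of $Y_1=Y_0+R$, and $\Psi_t=\phi^{-t}\circ a^t$. For $T\ge1$ let
$$S_T=\{z\in Z:\ a^tz\mbox{ is defined and }|a^tz|\le\e\ \ \forall t\in[0,T]\}.$$

We claim that $\Psi_t(x)-x$ and each of its derivatives in $(t,x)$ are $O(T^{-\infty})$ on $[0,T]\times S_T$, as $T\to\infty$. For $(t,z)$ in this set, the orbit of $a^tz$ stays in the ball of radius $\e$ for a time $T/2$, forwards or backwards. The maximal distance to $K$ of the points of $Z$ with this property is semialgebraic in $T$, and tends to $0$ by compactness. Hence $\mathrm{dist}(a^tz,K)=O(T^{-\rho})$ for some $\rho>0$.

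Next, $a^tx$ is the $\R^n$-component of $a^t\ell(x)$ divided by $d(t,x)=\la a^t\ell(x),f\ra$, and its Jacobian matrix lies in $d^{-1}\mathrm O(p,q)$. The identity $\ell(z)=d(t,z)a^{-t}\ell(a^tz)$ bounds $1/d(t,z)$ by a polynomial in $T$. Fix $m_0$ large. On the ball of radius $T^{-m_0}$ around $z$, and for $t\in[0,T]$, each derivative of $a^t$ and its inverse Jacobian matrix are then polynomially bounded in $T$, and $a^t$ takes values within $O(T^{-\rho})$ of $K$. So the time-dependent field $(a^t)^*R$ is $O(T^{-\infty})$ on this ball, with all its derivatives. Up to time $T$, its flow is $\id+O(T^{-\infty})$ in the same sense on the ball of half the radius. This flow is $a^{-t}\circ\phi^t=\Psi_t^{-1}$, which proves the claim.

We now evaluate $\Psi_t$ at a smoothed exit time. Choose a smooth function $\chi(z)\ge0$ which vanishes for $|z|\le\e/4$, and whose time integral exceeds $2$ along every arc of a $Y_0$-orbit in $Z$ crossing the shell $\e/3\le|z|\le\e/2$. We regard it as a function on $\R^n$. Choose a smooth $\theta:\R\to[0,1]$ with $\theta(0)=1$ and $\theta=0$ on $[1,\infty)$. Let $U$ be a small neighborhood of $0$ in $Z$. On $U$, the exit time $T(z)=\sup\{T:z\in S_T\}\le\infty$ is large. The set
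$$\Omega=\Big\{z\in U:\ \int_0^{T(z)}\chi(a^tz)\,dt>1\Big\}$$
is open in $Z$. For $x\in\R^n$ near $\Omega$ we define
$$\tau(x)=\int_0^\infty\theta\Big(\int_0^t\chi(a^sx)\,ds\Big)dt,\qquad\Phi(x)=\Psi_{\tau(x)}(x),$$
where the integration in $t$ stops once the inner integral exceeds $1$. These maps are smooth. As $\chi$ vanishes near $U$, we have $\tau(a^sx)=\tau(x)-s$ for small $s$, so $\Phi\circ a^s=\phi^s\circ\Phi$. Also $\xi_H\tau=0$, and both flows preserve $Z$ and preserve $\xi_H$ to infinite order along $Z$. Hence
\begin{equation}\label{conj}
d\Phi(Y_0)=Y_1\circ\Phi,\qquad d\Phi(\xi_H)=\xi_H\circ\Phi
\end{equation}
hold to infinite order along $\Omega$.

For $z\in\Omega$, take $T=T(z)$ if this is finite, and any sufficiently large $T$ otherwise. Then $\tau(z)\le T$, and each derivative of $\tau$ at $z$ is bounded by a polynomial in $T$ which does not depend on $z$. By the claim, each derivative of $\Phi-\id$ at $z$ is $O(T(z)^{-\infty})$, and is zero if $T(z)=\infty$.

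If $z_0\in U\setminus\Omega$, its forward orbit stays in $|z|\le\e/2$. So $z_0\in K$, and $T(z)\to\infty$ as $z\to z_0$. Thus the Taylor coefficients of $\Phi-\id$ along $\Omega$ tend to zero at $z_0$ with all their derivatives. They extend by zero to smooth functions on $U$, flat along $U\setminus\Omega$. Since $R$ is flat there too, \eqref{conj} holds for the resulting Taylor series along all of $U$.

Near $0$ we have $\xi=\xi_H+Y_1$ and $\xi_C=\xi_H+Y_0$. Also $0\notin\Omega$, so $\Phi$ is tangent to the identity at $0$. By \eqref{conj}, the components of $\Phi^{-1}$ have weights $\alpha_i$ and define the required adapted chart.
\end{proof}

The last ingredient is a standard variant of Sternberg's theorem \cite{st}. We recall its proof by the path method.

\begin{elem}\label{stern}
Let $Y_0,Y_1$ be vector fields vanishing at $0$ and tangent to a coordinate subspace $\{y=0\}$, with $Y_1-Y_0$ flat along this subspace. If the eigenvalues of their linear part transverse to $\{y=0\}$ all have negative real part, or all have positive real part, then $Y_0$ and $Y_1$ are smoothly conjugate near $0$.
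\end{elem}

\begin{proof}
We may assume that the real parts are negative. Cut off the non-linear terms in a small ball, and put $R=Y_1-Y_0$ and $Y_s=Y_0+sR$ for $s\in[0,1]$. The flow $\phi^t_s$ of $Y_s$ is complete. In a suitable norm $|y(\phi_s^tx)|\le e^{-\rho t}|y(x)|$ for $t\ge0$, with $\rho>0$. Each derivative of $\phi_s^{\pm t}$ grows at most exponentially in $t$, while each derivative of $R$ is $O(|y|^\infty)$. So $W_s=-\int_0^\infty(\phi_s^t)^*R\,dt$ is smooth in $(s,x)$, vanishes at $0$, and satisfies $[W_s,Y_s]=-R$. The flow $\psi_s$ of the time-dependent field $W_s$ then satisfies $\psi_s^*Y_s=Y_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In the chart of Lemma \ref{step3}, $R=\xi-\xi_C$ is flat along $Z$. Choose a smooth function $\theta$ of $w\ne0$, homogeneous of degree $0$, equal to $0$ near $\{w^+=0\}$ and to $1$ near $\{w^-=0\}$. Then $\theta R$ and $(1-\theta)R$ extend smoothly by zero across $Z$. They are flat along $\Sigma$ and $\{w^-=0\}$ respectively. By Lemma \ref{stern} with $y=w^+$, the field $\xi$ is conjugate to $\xi-\theta R=\xi_C+(1-\theta)R$. By the same lemma with $y=w^-$, this field is conjugate to $\xi_C$. If one of the groups $w^\pm$ is empty, the corresponding difference is zero and that step is not needed.
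\end{proof}

\section{The essential set of a conformal vector field}

Although the conjugacy in Theorem \ref{main} need not be conformal, it preserves essential points. Indeed, each positive density is the volume density of exactly one metric in $c$, so $\xi$ preserves a metric in $c$ if and only if it preserves a positive density. This leads to the following statement, in which we use that the divergence of a vector field at a zero does not depend on the metric.

\begin{ath}\label{ess}
Let $x_0$ be an essential point of a conformal vector field $\xi$ in signature $(p,q)$, with $p+q\ge3$.
\begin{enumerate}
\item Near $x_0$, the essential set is a submanifold of dimension at most $\min(p,q)$.
\item If $\dv\xi(x_0)=0$, the Weyl and Cotton tensors vanish to infinite order at $x_0$.
\end{enumerate}
If $(M,c)$ is connected, analytic and not conformally flat, the essential points are exactly the zeros of $\xi$ at which $\dv\xi\ne0$, and every component of the zero set is a submanifold.
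\end{ath}

\begin{proof}
Essential points are zeros, since a non-vanishing field locally preserves a density. For (1), we may assume $\xi=\xi_C$ by Theorem \ref{main}. If $Ce=\lambda e$, the zeros near $0$ are given by $C\ell(x)=\lambda\ell(x)$.

A zero is inessential if and only if its holonomy is conjugate under $P$ into $\mathfrak{so}(p,q)\subset\g_0$. Indeed, an invariant metric gives an invariant reduction of $B$ to $\mathrm O(p,q)$, and conversely a field with such a holonomy is conjugate to a trace-free linear field. For a zero $x$ of $\xi_C$, this condition says that $C\ell(x)=0$ and that $\ker C$ is not orthogonal to $\ell(x)$. So the essential set near $0$ is $\{\ell(x)\in\Pi\}$, where
$$\Pi=\ker(C-\lambda)\ \mbox{ if }\lambda\ne0,\qquad\Pi=\ker C\cap\im C\ \mbox{ if }\lambda=0.$$
The space $\Pi$ is totally null and contains $e$. Hence this set is the totally null subspace $\Pi\cap\R^n$ of $\R^{p,q}$, which proves (1).

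A linearizable zero with vanishing divergence is inessential, so (2) follows from Theorem \ref{flat}. Under the last hypothesis all zeros are linearizable, again by Theorem \ref{flat}. The zero set of a linear field is a subspace, and such a field preserves a density near $0$ exactly when it is trace-free.
\end{proof}

For a Riemannian metric, (1) is the theorem of \cite{bmo} in dimension at least $3$. In indefinite signature it was obtained by other means in \cite{d2}. The last assertion shows that the quadric singularities of the zero set, described in \cite{d1}, can occur on a connected analytic manifold only if it is conformally flat.

\end{document}
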